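\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\spl}{\operatorname{SL}}
\newcommand{\aff}{\operatorname{Aff}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Subconvexity and the number of quintic fields]
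{On subconvexity in the level aspect and the number of quintic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count irreducible integral orbits of the prehomogeneous vector space
$(\gl_5\times\gl_4,\wedge^2\aff^5\otimes\aff^4)$ in certain congruence lattices, beyond the range of Poisson summation. It follows that the smoothed number of quintic fields of discriminant about $X$ has error term $O(X^{9/10-\delta})$ for some $\delta>0$.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the prehomogeneous vector space
\begin{equation}\label{eq:PV}
G=(\gl_5\times\gl_4)/\{(tI_5,t^{-2}I_4)\},\qquad V=\wedge^2\aff^5\otimes\aff^4 .
\end{equation}
Its generic rational orbits correspond to \'etale quintic algebras (Wright--Yukie \cite{WY}), and its singular rational orbits were determined by Tajima--Yukie \cite{TY}. The program of \cite{WY} is to study quintic fields through the zeta function of this space. That requires information on the poles, and a way to pass from all integral orbits to maximal orders. We deal with both problems.

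We write $x\in V$ as a quadruple $(A_1,\dots,A_4)$ of alternating forms in five variables. Its discriminant $P(x)$ has degree $40$. We call $x\in V_\Q$ \emph{irreducible} if $P(x)\ne0$ and its quintic algebra is a field. Throughout, we fix a signature of quintic fields, the corresponding open $G_\R$-orbit $V^+\subset V_\R$, and $\psi\in C_c^\infty(\R_{>0})$.

\begin{defn}
\begin{itemize}
\item[(1)] Let $q$ be squarefree. A \emph{flag} $F$ modulo $q$ is a choice, for each $p\mid q$, of subspaces $L_p\subset U_p\subset\F_p^5$ of dimensions $1$ and $3$. We put
\[
M_F=\{A\in\wedge^2\Z^5\mid A(L_p,U_p)=0\text{ for all }p\mid q\},\quad
\Phi_q(x)=\#\{F\mid x\in M_F^4\}.
\]
\item[(2)] For a periodic $G_\Z$-invariant function $\phi$ on $V_\Z$, let $\overline\phi$ be its mean and
\[
N(\phi,Y)=\sum_x\frac{\phi(x)}{\#G_{\Z,x}}\,\psi(|P(x)|/Y),
\]
where $x$ runs through the irreducible $G_\Z$-orbits in $V_\Z\cap V^+$.
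\item[(3)] A \emph{family} $\Sigma$ is the set of isomorphism classes of quintic fields $K$ of the fixed signature such that $K\otimes\Q_p$ lies in a prescribed set for finitely many $p$.
\end{itemize}
\end{defn}

Bhargava \cite{Bh} proved that, for fixed $\phi$,
\begin{equation}\label{eq:Bh}
N(\phi,Y)=\kappa\,\overline\phi\,Y\int_0^\infty\psi+o(Y).
\end{equation}
Here $\kappa$ is the volume of $G_\Z\backslash\{x\in V^+\mid |P(x)|\le1\}$. His work also gives the density $c_\Sigma=\lim X^{-1}\#\{K\in\Sigma\mid |D_K|\le X\}$, where $D_K$ is the discriminant.

\begin{thm}[Main Theorem]\label{thm:main}
There are absolute constants $\delta_1,\delta>0$ with the following properties.
\begin{itemize}
\item[(1)] Let $q$ be squarefree and $q^{8-\delta_1}\le Y\le q^{8+\delta_1}$. Suppose that $|\phi|\le1$ and that $\phi$ has a period which is prime to $q$ and at most $q^{\delta_1}$. Then
\[
N(\phi\,\Phi_q,Y)=\kappa\,\overline\phi\;\overline{\Phi_q}\,Y\int_0^\infty\psi+O_\psi(Yq^{-\delta_1}).
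\]
\item[(2)] For every family $\Sigma$,
\[
\sum_{K\in\Sigma}\psi(|D_K|/X)=c_\Sigma X\int_0^\infty\psi+O_{\psi,\Sigma}(X^{9/10-\delta}).
\]
The series $\sum_{K\in\Sigma}|D_K|^{-s}$ continues to $\re s>9/10-\delta$ and is holomorphic there, except for at most a simple pole at $s=1$.
\end{itemize}
\end{thm}

The exponents have the following meaning. There are about $q^8$ lattices $M_F^4$, each of index $q^8$ in $V_\Z$. Poisson summation leaves an error of size $1$ for each lattice. This is the convexity bound, and it gives no asymptotic formula when $Y\le q^8$. In (1) we obtain one even when most of the lattices have no point in the region being counted.

The function $\Phi_q$ counts subrings of index $q$ in a maximal order, so it controls the sieve from orders to fields. With the convexity bound, a sieve truncated at $Q$ has error $Q^9+X/Q\ge X^{9/10}$. In addition, the $b$-function of \eqref{eq:PV} allows a pole at $s=9/10$. Statement (2) passes both obstacles, and shows in particular that the count of quintic fields has no term of order $X^{9/10}$. We do not compute $\delta$, and we do not reach the exponent $5/6$ of the secondary terms in the cubic and quartic cases.

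Kable--Yukie \cite{KY} bounded the number of quintic fields by $O(X^{1+\ve})$, and Bhargava \cite{Bh} found the asymptotic formula. Power savings for the sharp count are due to Shankar--Tsimerman \cite{ST1} (see also \cite{EPW}). They rest on the lattice point count of \cite{Bh}, whose error term is $O(X^{39/40})$. For the smoothed count of quartic fields, Shankar--Tsimerman \cite{ST2} obtained secondary terms from the Shintani zeta function. We take from \cite{BST}, \cite{BTT} and especially \cite{ST2} the idea of isolating the subrings of index $p$ in the sieve. Subconvexity in the $t$-aspect for the cubic Shintani zeta function is due to Hough--Lee \cite{HL}.

To prove (1), we regard the $M_F$ as points of one closed $\spl_5(\R)$-orbit in the space of lattices of rank $10$. This orbit is equidistributed by a theorem of Einsiedler--Margulis--Mohammadi--Venkatesh \cite{EMMV}. As in Eskin--Margulis--Mozes \cite{EMM}, the counting function is unbounded, and the main task is to control it near infinity. We do this using the quintic del Pezzo surface attached to an irreducible point. The pole at $9/10$ is excluded by means of the $61$ strata of \cite{TY}.

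Section \ref{sec:notation} contains notation and the known results we use. In Sections \ref{sec:local1} and \ref{sec:local2} we estimate local orbital integrals. In Section \ref{sec:strata} we exclude the pole at $9/10$, and in Section \ref{sec:convexity} we prove the convexity bound. Sections \ref{sec:short} and \ref{sec:equi} prove Theorem \ref{thm:main} (1). Section \ref{sec:fields} proves (2).

\section{Notation}\label{sec:notation}

The letter $C$ denotes an absolute constant which may change from line to line. We fix a sufficiently large absolute constant $p_0$.

Let $x_{ijk}$ be the $(i,j)$-entry of $A_k$. For $g=(g_1,g_2)\in G$ let $\chi(g)=(\det g_1)^{16}(\det g_2)^{10}$. This is the determinant of $g$ on $V$, and $P(gx)=\chi(g)P(x)$. For $t\in\Z^5$ and $u\in\Z^4$, let $p^{(t;u)}\in G_{\Q_p}$ be the diagonal element which multiplies $x_{ijk}$ by $p^{t_i+t_j+u_k}$. Let $\Pf(x)$ be the vector of the five signed $4\times4$ Pfaffians of $\sum v_kA_k$. They are quadratic forms in $v$, and
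\begin{equation}\label{eq:pf}
\Pf(gx)(v)=(\det g_1)\,{}^tg_1^{-1}\Pf(x)(vg_2).
\end{equation}

To remove reducible algebras we also need the spaces for degrees $1,2,3,4$. These are $0$, $\aff^1$, binary cubic forms, and pairs of ternary quadratic forms. Their groups are $1$, $\gl_1$ acting through squares, $\gl_2$, and $(\gl_3\times\gl_2)/\gl_1$. For a partition $\nu$ of $5$ we take the product of the spaces for its parts. When $\nu$ is specified, $G,V,P,\chi$ refer to this product. Otherwise $\nu=(5)$.

We have $n:=\dim V=\dim G$, and $n\le12$ if $\nu\ne(5)$. We identify $V$ with its dual in the standard way, so that the dual action is given by an involution $g\mapsto g^\iota$ with $\chi(g^\iota)=\chi(g)^{-1}$. Let $V^\sst=\{P\ne0\}$.

We use the following known facts.
\begin{itemize}
\item[(F1)] Over a field of characteristic $0$, the rational orbits in $V^\sst$ correspond to tuples $K$ of \'etale algebras of degrees $\nu$, with stabilizer $\aut K$ \cite{WY}. For $p>p_0$, the orbit map at a split point of $V_{\Z_p}$ with unit discriminant is \'etale over $\Z_p$.
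\item[(F2)] An integral point $x$ gives a ring of discriminant $P(x)$, and a maximal order comes from exactly one integral orbit (with the usual normalization at $2$ in degree $2$). A cubic ring, or a quartic ring of trivial content, has a unique resolvent \cite{B3}. In degree $5$ the ring $R$ comes with a basis of $R/\Z$, on which $g$ acts by $(\det g_1)^2(\det g_2)g_2$, and maximality at $p$ is a condition modulo $p^2$ \cite{B4}.
\item[(F3)] For $x\in V_\Q^\sst$, the section $S_x$ of $\Gr(2,5)$ by the hyperplanes $A_1,\dots,A_4$ is a smooth quintic del Pezzo surface. The Galois action on its Picard group, through the Weyl group $\mathfrak S_5$, is the one given by the algebra of $x$. For these surfaces see \cite[\S8.5]{Do}.
\item[(F4)] We have $P(\partial)P^{s+1}=b(s)P^s$. The roots of $b(-s)$ are among the numbers $a$ and $2-a$ with $a\in\{1,\frac9{10},\frac56,\frac34,\frac7{10},\frac23\}$. If $\nu\neq(5)$, only $a=1,\frac56,\frac34$ can occur \cite{Ki}, \cite{Uk}.
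\item[(F5)] There are $O(X)$ fields of degree at most $5$ with $|D_K|\le X$ (see \cite{Bh}).
\end{itemize}

An element of order $5$ fixes only the multiples of the canonical class in the Picard group in (F3). So \emph{if $x$ is irreducible, every curve on $S_x$ defined over $\Q$ has degree divisible by $5$}.

For $K$ over $\Q_p$, put $d=d(K)=\operatorname{ord}_pD_K$ and choose $x_K$ in the orbit of $K$ with $|P(x_K)|_p=p^{-d}$. If $p>p_0$, we take the point of the maximal order. Then $d\le4$, and $d\le3$ if $\nu\neq(5)$. For a Schwartz--Bruhat function $\varphi$ put
\[
W(\varphi,K,s)=\int_{G_{\Q_p}}\varphi(gx_K)|\chi(g)|_p^s\,dg,\qquad \vol(G_{\Z_p})=1.
\]
The invariant measure on $V^\sst$ is $|P(y)|^{-1}dy$. So for $\varphi\ge0$, uniformly in $p$,
\begin{equation}\label{eq:mass}
W(\varphi,K,1)\asymp p^{d}\int_{G_{\Q_p}x_K}\varphi(y)\,dy .
\end{equation}

Let $\one$ be the characteristic function of $V_{\Z_p}$. For $\Phi=\bigotimes_p\varphi_p$ with $\varphi_p=\one$ for almost all $p$, and a fixed open real orbit, we put
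\[
\xi(\Phi,s)=\sum_K\frac{|D_K|^{-s}}{\#\aut K}\prod_pW(\varphi_p,K\otimes\Q_p,s).
\]
The sum is over all $K$ over $\Q$ which belong to that real orbit. If $\nu=(5)$ and $\Phi$ is a $G_{\widehat\Z}$-invariant function on $V_{\widehat\Z}$, then, as $G$ has class number one, $\xi(\Phi,s)$ is the sum of $\Phi(x)|P(x)|^{-s}/\#G_{\Z,x}$ over integral orbits. We write $\sigma=\re s$ and $\sigma_0=0.899$.

\section{Local orbits (1)}\label{sec:local1}

In this section and the next, $p>p_0$, and all implied constants are absolute. Let $\cX_j$ be the set of cosets $G_{\Z_p}g$ such that $gx_K\in V_{\Z_p}$ and $|\chi(g)|_p=p^{-2j}$. Each of them gives a subring of index $p^j$ in $\cO=\cO_K$. Put $n_j=\#\cX_j$. Then $n_0=1$ and $W(\one,K,s)=\sum_jn_jp^{-2js}$.

By (F4) and \cite[Theorem 10.6]{Ko}, the log canonical threshold of $P$ is at least $c$, where $c=2/3$ for $\nu=(5)$ and $c=3/4$ otherwise. Denef's formula \cite{De} for a resolution with good reduction gives
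\[
\vol\{y\in V_{\Z_p}\mid\operatorname{ord}_pP(y)=m\}\ll(m+1)^{40}p^{-\lceil cm\rceil}.
\]
So by \eqref{eq:mass},
\begin{equation}\label{eq:lct}
n_j\ll(j+1)^{40}p^{\lfloor(1-c)(2j+d)\rfloor}.
\end{equation}
If $\nu\ne(5)$, then $n_1\ll1$ by (F2), since $\cO$ has $O(1)$ subrings of index $p$. Hence
\begin{equation}\label{eq:Wred}
W(\one,K,s)=1+O(p^{-2\sigma})\qquad(\sigma\ge\sigma_0).
\end{equation}
For $\nu=(5)$ this follows from Proposition \ref{prop:n} below. We assume $\nu=(5)$ for the rest of the section.

\begin{lem}\label{lem:subrings}
The ring $\cO$ has $O(1)$, $O(p)$, $O(p^2)$ subrings of index $p$, $p^2$, $p^3$ respectively. If $d=0$, it has $O(1)$ subrings of index $p^2$.
\end{lem}
\begin{proof}
Let $R\subset\cO$ have index $p^j$. By \cite{FO}, a maximal proper subring of $R$ is the inverse image of a subfield $k$ of a quotient of $R$ which is a field, $k\times k$ or $k[\epsilon]/(\epsilon^2)$. So there are $O(p^{e-1})$ of them, where $e$ is the maximum of $1$ and the embedding dimensions of the local factors of $R/pR$. Here we used that a factor of embedding dimension at least $2$ has residue field $\F_p$.

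Let $\gm$ be a maximal ideal of $R$ with residue field $\F_p$, and put $[\cO:\gm\cO]=p^\mu$. Then $\mu$ is the multiplicity of the one-dimensional Cohen--Macaulay ring $R_\gm$, so $\dim\gm/\gm^2\le\mu$. Also $R$ is contained in $\Z_p+\gm\cO$, which has index $p^{\mu-1}$. Therefore $e\le j+1$. If $j=2$ and $e=3$, then $R=\Z_p+\gm\cO$, and there are $O(1)$ such rings because $p\in\gm\cO$. If $d=0$ and $j=1$, then $R_\gm$ has rank $\mu\le2$, so $e=1$. The lemma follows by descending from $\cO$ through maximal subrings.
\end{proof}

\begin{lem}\label{lem:pf}
Let $x=gx_K$ represent an element of $\cX_j$.
\begin{itemize}
\item[(1)] If the five Pfaffians of $x$ are linearly independent modulo $p$, then no other element of $\cX_j$ gives the same subring.
\item[(2)] They are independent if $j\le2$. They are dependent for only $O(p^2)$ elements of $\cX_3$.
\end{itemize}
\end{lem}
\begin{proof}
(1) Suppose that $hx$ gives the same subring. Then $(\det h_1)^2(\det h_2)h_2\in\gl_4(\Z_p)$. So $h_2\in p^a\gl_4(\Z_p)$ with $5a+2\operatorname{ord}_p\det h_1=0$. Since $a$ is even, we may change the representative of $h$ so that $a=0$. By \eqref{eq:pf}, ${}^th_1^{-1}$ is integral. Hence $h\in G_{\Z_p}$.

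(2) If the Pfaffians are dependent, we may assume that the upper left $4\times4$ blocks of the $A_k$ span a totally isotropic space for the Pfaffian modulo $p$. There are two types of maximal isotropic spaces. So after applying $G_{\Z_p}$, one of the following holds modulo $p$:
\[
\text{(i) }x_{12k}=x_{13k}=x_{23k}=0\text{ for all }k,\qquad
\text{(ii) }x_{12k}=x_{13k}=x_{14k}=0\text{ for all }k.
\]
In case (i), $p^{(-1,-1,-1,0,0;1,1,1,1)}x$ is integral, so $j\ge4$. In case (ii) we may also assume $x_{15k}\equiv0$ for $k\le3$. Then $p^{(-1,0,0,0,0;0,0,0,1)}x$ is integral, so $j\ge3$.

If $j=3$, this last point lies in $G_{\Z_p}x_K$. Write $x_K=(A_k)$. The coset of $x$ is then determined by a point $v\in\mathbb P^3(\F_p)$ and a hyperplane of $\F_p^5$ on which $\sum v_kA_k$ vanishes. This form is non-zero by maximality. So it has rank $2$, and there are $p+1$ such hyperplanes. The point $v$ lies on five independent quadrics. Their intersection has dimension at most $1$, so there are $O(p)$ choices of $v$.
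\end{proof}

We put $m_j=\sum_{g\in\cX_j}\Phi_p(gx_K)$, so that $W(\Phi_p,K,s)=\sum_jm_jp^{-2js}$.

\begin{prop}\label{prop:n}
\begin{itemize}
\item[(1)] $n_1\ll1$, $n_2\ll p$ and $n_3\ll p^2$. If $d=0$, then $n_2\ll1$.
\item[(2)] $m_0=n_1$ and $m_j\le n_jn_{j+1}$.
\end{itemize}
\end{prop}
\begin{proof}
(1) follows from the two lemmas.

(2) Let $a=p^{(0,0,0,1,1;-1,-1,-1,0)}$, so that $|\chi(a)|_p=p^{-2}$. The cosets $G_{\Z_p}h$ in $G_{\Z_p}aG_{\Z_p}$ correspond to pairs of three-dimensional subspaces $U\subset\F_p^5$, $\Pi\subset\F_p^4$. For integral $x$, the point $hx$ is integral if and only if $\sum v_kA_k$ vanishes on $U$ for all $v\in\Pi$.

Fix $U$, and let $r$ be the dimension of the span of the $A_k|_U$. If $r\ge2$, there is no such $\Pi$, and there is no line $L\subset U$ with all $A_k(L,U)=0$. If $r=1$, there is one of each. If $r=0$, there are more $\Pi$ than $L$. This last case is (i) above, so it does not occur for $x_K$. Therefore $m_j\le n_jn_{j+1}$, and it remains to show that all of $\cX_1$ lies in the double coset of $a$.

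Let $h$ represent an element of $\cX_1$. By (F2), $h_2$ has elementary divisors $p^e,p^e,p^e,p^{e+1}$ with $5e+1+2\operatorname{ord}_p\det h_1=0$. Since $e$ is odd, we may take $e=-1$. After moving $x_K$ by $G_{\Z_p}$, we have $h=p^{(t;-1,-1,-1,0)}$ with $t$ increasing and $\sum t_i=2$. Every Pfaffian of $x_K$ and of $hx_K$ is non-zero modulo $p$, so \eqref{eq:pf} gives $0\le t_i\le2$. If $t=(0,0,0,0,2)$, then $p^{(0,0,0,0,1;-1,-1,-1,0)}x_K$ is integral, which contradicts maximality. Hence $h=a$.
\end{proof}

\begin{prop}\label{prop:m}
\begin{itemize}
\item[(1)] $\int\Phi_p^2\ll1$.
\item[(2)] $\sum_{j\ge1}m_jp^{-2j}\ll p^{-1/2}$. If $d=0$, this sum is $O(p^{-2})$.
\item[(3)] If $d\le3$ and $\sigma\ge\sigma_0$, then $W(\Phi_p,K,s)\ll1$.
\end{itemize}
\end{prop}
\begin{proof}
A flag is the same as a line $L\wedge U$ on $\Gr(2,5)$, and $\Phi_p(x)$ counts the lines orthogonal to $x$. Pairs of equal, meeting and disjoint lines form irreducible varieties of dimensions $8,12,16$. They impose $8,12,16$ linear conditions on $x$. So the three incidence varieties are irreducible of dimension $40$, which gives (1). All three kinds of pairs occur on a smooth quintic del Pezzo surface, so $P$ vanishes identically on none of these varieties. Hence $\int_{p\mid P}\Phi_p^2\ll p^{-1}$.

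By Cauchy's inequality and \eqref{eq:mass},
\[
\sum_{j\ge3}m_jp^{-2j\sigma}\ll p^{(d-1)/2}\Big(\sum_{j\ge3}n_jp^{-2j(2\sigma-1)}\Big)^{1/2}.
\]
By Proposition \ref{prop:n} and \eqref{eq:lct}, the inner sum is $O(p^{-4})$ for $\sigma=1$. It is $O(p^{-2})$ for $\sigma\ge\sigma_0$. Finally $m_1\ll p$ and $m_2\ll p^3$, and each of these improves by a factor $p$ if $d=0$. This proves (2) and (3).
\end{proof}

By \eqref{eq:Wred} and (F5), every $\xi(\Phi,s)$ converges absolutely for $\sigma>1$. Since $\Phi_p\ll p^8$, Proposition \ref{prop:m} (2) gives $W(\Phi_p^{17/16},K,1)\ll1$. For $p\le p_0$ this is trivial. So for all squarefree $q$,
\begin{equation}\label{eq:apriori}
\sum_{x\in G_\Z\backslash V_\Z,\ P(x)\ne0}\Phi_q(x)^{17/16}|P(x)|^{-1-\ve}\ll_\ve q^\ve .
\end{equation}

\section{Local orbits (2)}\label{sec:local2}

In this section $\nu$ is arbitrary.

\begin{defn}
A collection $(\varphi_p)_{p>p_0}$ of Schwartz--Bruhat functions has \emph{type} $(a,b)$ if $|P|_p\le p^C$ on the supports of $\varphi_p$ and $\widehat\varphi_p$, and for all $K$,
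\[
W(|\varphi_p|,K,1)\ll p^{a+\min(d,1)},\qquad W(|\widehat\varphi_p|,K,1)\ll p^{b+\min(d,1)}.
\]
\end{defn}

Suppose that $\varphi$ is a function on $V_{\Z_p}/pV_{\Z_p}$. Then $\widehat\varphi$ is supported in $p^{-1}V_{\Z_p}$, whose characteristic function has $W(\cdot,K,1)\ll p^n$. By Cauchy's inequality, \eqref{eq:mass} and Plancherel's formula,
\begin{equation}\label{eq:modp}
W(|\widehat\varphi|,K,1)\ll p^{(n+d)/2}\|\varphi\|_2 .
\end{equation}

Let $C_0$ be an absolute bound for $m_0$. Let $\Phi_p^\flat$ equal $\Phi_p$ where $\Phi_p>C_0$, and $0$ elsewhere.

\begin{lem}\label{lem:typePhi}
$\Phi_p$ has type $(0,8)$, and $\Phi_p^\flat$ has type $(-3/2,21)$.
\end{lem}
\begin{proof}
For the standard flag, $M_F^4$ is defined by $p\mid x_{12k},x_{13k}$. The element $p^{(1,0,0,0,0;0,0,0,0)}$ carries the dual lattice to the lattice defined by $p\mid x_{14k},x_{15k}$, which belongs to another flag. Hence
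\[
W(\widehat\Phi_p,K,s)=p^{16s-8}W(\Phi_p,K,s).
\]
Since $\widehat\Phi_p\ge0$, the first statement follows. The function $\Phi_p^\flat$ vanishes at $x_K$, so the second follows from Proposition \ref{prop:m} and \eqref{eq:modp}.
\end{proof}

\begin{prop}\label{prop:delta}
For each $K$ there is a function $\varphi_K$ such that, for all $s$, $W(\varphi_K,K',s)$ is $1$ if $K'\cong K$ and $0$ otherwise. It can be chosen with the following type.
\[
\begin{array}{|c|c|c|}\hline
&d(K)=0&d(K)>0\\ \hline
\nu=(5)&(0,21)&(-1,23)\\ \hline
\nu\ne(5)&(0,13/2)&(-1,8)\\ \hline
\end{array}
\]
\end{prop}
\begin{proof}
If $d=0$, we take the characteristic function of $G_{\Z_p}x_K$ and use \eqref{eq:modp}.

In general we use lattices of the kind introduced by Moy--Prasad \cite{MP}. Let $E/\Q_p$ be the splitting field of $K$, with uniformizer $\pi$. Its degree is prime to $p$. Write $x_K=gx_0$, where $g\in G_E$ and $x_0$ is the split point of (F1). For every $\tau$ in the Galois group, $g^{-1}\tau(g)$ lies in the finite group $G_{x_0}\subset G_{\Z_p}$. So $gV_{\cO_E}$ and $gG_{\cO_E}g^{-1}$ are Galois stable. Put
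\[
\Lambda_0=V_{\Q_p}\cap gV_{\cO_E},\quad \Lambda_1=V_{\Q_p}\cap\pi gV_{\cO_E},\quad
J=G_{\Q_p}\cap gG_{\cO_E}g^{-1},\quad\Omega=Jx_K .
\]
We need three properties.

First, $\Omega+\Lambda_1=\Omega$. Indeed, for $y\in x_K+\Lambda_1$, Hensel's lemma gives a unique $h\equiv1\pmod\pi$ with $y=ghg^{-1}x_K$. By uniqueness $ghg^{-1}$ is Galois invariant, so it lies in $J$.

Second, $\vol\Omega\gg\vol\Lambda_0$. By \cite[\S3]{Ed}, the Galois fixed points of the Weil restriction form a smooth group scheme over $\Z_p$ with $J$ as its group of points. Its special fiber has at least $(p-1)^n$ rational points. The differential of the orbit map carries its Lie algebra onto $\Lambda_0$, and the fibers of $J\to\Omega$ have at most $120$ elements.

Third, $\vol\Lambda_0\vol\Lambda_1=p^{-2d-n}$. To see this, extend scalars to the maximal unramified extension and let $e$ be the ramification index. Choose an integral basis $(v_i)$ of $V$ consisting of eigenvectors for the image of inertia in $G_{x_0}$. For a suitable $\pi$, both lattices have bases of the form $(\pi^{b_i}gv_i)$, where $b_i$ modulo $e$ is determined by the eigenvalue. We have $0\le b_i<e$ for $\Lambda_0$ and $0<b_i\le e$ for $\Lambda_1$. The eigenvalues are stable under inversion, since $G_{x_0}$ is a product of symmetric groups. So the $2n$ exponents add up to $ne$. Also $|\chi(g)|_p=p^{-d}$.

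Let $\varphi_K$ be the multiple of the characteristic function of $\Omega$ with $W(\varphi_K,K,s)=1$. By \eqref{eq:mass}, its value on $\Omega$ is $\asymp p^{-d}/\vol\Omega$. Its Fourier transform is supported in the dual lattice of $\Lambda_1$, which lies in $p^{-1}g^\iota V_{\cO_E}$. Therefore
\[
\|\widehat\varphi_K\|_1\le(\vol\Lambda_1)^{-1/2}\|\varphi_K\|_2\ll p^{-d}(\vol\Lambda_0\vol\Lambda_1)^{-1/2}=p^{n/2}.
\]
By \eqref{eq:mass}, $W(|\widehat\varphi_K|,K',1)\ll p^{n/2+d(K')}$, which gives the stated types.
\end{proof}

For $p\le p_0$, a function $\varphi_K$ with the first property is obtained from a small neighborhood of $x_K$.

\section{Singular strata}\label{sec:strata}

Let $f$ be a smooth function with compact support in the chosen real orbit. For $\sigma>1$,
\begin{align*}
Z(f\otimes\Phi,s)&:=\int_{G_\A/G_\Q}|\chi(g)|^s\sum_{x\in V^\sst_\Q}(f\otimes\Phi)(gx)\,dg\\
&=c\,\xi(\Phi,s)\int f|P|^{s-1}
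\end{align*}
with a constant $c\neq0$. Suppose that $\widehat f\otimes\widehat\Phi$ vanishes at all $G_\A$-translates of singular rational points. We split the integral at $|\chi(g)|=1$ and apply Poisson summation. It follows that $Z$ is entire and bounded in vertical strips, and
\begin{equation}\label{eq:FE}
Z(f\otimes\Phi,s)=Z(\widehat f\otimes\widehat\Phi,1-s).
\end{equation}
As in Sato--Shintani \cite{SS}, this applies to $P(\partial)f$ in place of $f$, for every $\Phi$. We have
\begin{equation}\label{eq:b}
Z(P(\partial)f\otimes\Phi,s)=\pm c\,b(s-2)\,\xi(\Phi,s)\int f|P|^{s-2}.
\end{equation}
So $b(s-2)\xi(\Phi,s)$ is entire. Let $l$ be a bound, for all $\nu$, on the multiplicity of the root $-1$ of $b$.

\begin{prop}\label{prop:poles}
$(s-1)^l\xi(\Phi,s)$ is holomorphic for $\sigma>5/6$.
\end{prop}
\begin{proof}
By (F4) we only have to exclude a pole at $9/10$ for $\nu=(5)$. Suppose that there is one. Fix a prime $p$ and vary only $\varphi_p$. Let $T(\widehat\varphi_p)$ be the Laurent coefficient of the highest polar order which occurs. Then $T$ is a non-zero distribution on $V_{\Q_p}$, and
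\[
T(\varphi(g\,\cdot))=|\chi(g)|_p^{-1/10}T(\varphi).
\]
If $\widehat\varphi_p$ is supported in $V^\sst$, then $\xi$ is entire by the above. So $T$ is supported on the singular set.

There are finitely many $G_{\Q_p}$-orbits. An orbit which is open in the support of $T$ carries a relatively invariant measure with the same character. Let $z$ be a point of this orbit and $N_z$ the normal space at $z$. Then
\begin{equation}\label{eq:modular}
|\det(g\mid N_z)|_p=|\chi(g)|_p^{9/10}\qquad\text{for all }g\in G_{\Q_p}\text{ fixing }z.
\end{equation}
Clearly $z\ne0$.

By \cite[Main Theorem and \S12]{TY}, the non-zero singular points form $61$ strata $S_\beta\cong G\times_{P_\beta}Y_\beta^\sst$. Each stratum is a single geometric orbit, and each of its rational orbits meets $Z_\beta^\sst$. So we may assume that $z\in Z_\beta$.

Scale $\beta$ to $(b_1,\dots,b_5;b'_1,\dots,b'_4)$ so that the differences $b_i-b_j$ and $b'_i-b'_j$ are integers with greatest common divisor $1$. Choose an integral vector $(t;u)$ with the same differences such that $t_i+t_j+u_k=0$ on the coordinates of $Z_\beta$. Then $p^{(t;u)}$ fixes $z$. The space $Y_\beta$ and the Lie algebra of $P_\beta$ are the sums of the non-negative weight spaces. So \eqref{eq:modular} says that $(a_1-a_2)/a_3=9/10$, where
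\begin{gather*}
a_1=\sum_{i<j,\,k}\max(0,-t_i-t_j-u_k),\qquad
a_2=\sum_{i<j}|t_i-t_j|+\sum_{i<j}|u_i-u_j|,\\
a_3=-16\sum t_i-10\sum u_k .
\end{gather*}
This forces $5\mid\sum t_i$. Since $\sum b_i=0$, the $b_i$ are then integers. In the list of \cite[\S12]{TY} this happens for exactly the following $12$ strata, numbered as there.
\[
\begin{array}{|c|l|c|c|c|c|}\hline
\text{No.}&(t;u)&a_1&a_2&a_3&(a_1-a_2)/a_3\\ \hline
1&(0,0,0,0,0;-1,0,0,0)&10&3&10&7/10\\
49&(-2,-1,0,1,2;-3,-1,0,1)&53&33&30&2/3\\
50&(-2,-1,0,1,2;-2,-1,0,1)&44&30&20&7/10\\
107&(-2,0,0,1,1;-2,-1,-1,2)&42&26&20&4/5\\
108&(-1,-1,0,1,1;-1,-1,0,0)&30&16&20&7/10\\
121&(-1,-1,0,0,2;-1,-1,0,1)&31&21&10&1\\
150&(-2,-1,0,1,2;-3,-2,-1,1)&67&33&50&17/25\\
151&(-2,-1,0,1,2;-3,-2,0,1)&61&34&40&27/40\\
152&(-2,-1,0,1,2;-3,-2,-1,0)&71&30&60&41/60\\
216&(-2,0,0,1,1;-3,-2,-1,-1)&72&21&70&51/70\\
281&(-1,0,0,0,1;-3,-3,-1,0)&73&19&70&27/35\\
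287&(-1,-1,0,0,2;-4,-1,-1,0)&70&26&60&11/15\\ \hline
\end{array}
\]
The value $9/10$ does not occur, which is a contradiction.
\end{proof}

\section{Convexity}\label{sec:convexity}

Let $S$ be a finite set of primes containing all $p\le p_0$, and fix test functions at the primes of $S$. Let $(\varphi_p^{(i)})$, $1\le i\le m$, be collections of types $(a_i,b_i)$. Consider $r=(r_1,\dots,r_m)$ with $r_1\cdots r_m$ squarefree and prime to $S$. Let $\Psi_r$ have the component $\varphi^{(i)}_p$ at $p\mid r_i$, and $\one$ at the other $p\notin S$.

\begin{prop}\label{prop:convex}
For $\sigma_0\le\sigma\le1+\ve$,
\[
\sum_{R_i\le r_i<2R_i}|(s-1)^l\xi(\Psi_r,s)|\ll|s|^C\prod_iR_i^{1+a_i\sigma+b_i(1-\sigma)+C\ve}.
\]
\end{prop}
\begin{proof}
Let $f_1=P(\partial)f$ and $Z(s)=\sum_r\epsilon_rZ(f_1\otimes\Psi_r,s)$, where $|\epsilon_r|\le1$. On the line $\sigma=1+\ve$,
\[
Z(s)\ll\sum_K|D_K|^{-1-\ve}\prod_i\sum_{r_i}r_i^{a_i+C\ve}\gcd(r_i,D_K)\ll\prod_iR_i^{1+a_i+C\ve}.
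\]
Here we used that $\sum_{r\le R}\gcd(r,D)$ is at most $R$ times the number of divisors of $D$. By \eqref{eq:FE}, the same bound with $b_i$ in place of $a_i$ holds on $\sigma=-\ve$. The three lines theorem bounds $Z(s)$ in between.

Given $s$, we take $f=f_0|P|^{-i\operatorname{Im}s}$ with a fixed $f_0\ge0$. The implied constants then grow polynomially in $|s|$, and the integral in \eqref{eq:b} is $\gg1$. This proves the required bound for $b(s-2)\sum\epsilon_r\xi(\Psi_r,s)$. We remove the zero of $b(s-2)$ at $9/10$ by Proposition \ref{prop:poles} and the maximum principle, and then choose the $\epsilon_r$.
\end{proof}

Let $\Sigma$ be a family, and suppose that $S$ contains the primes at which it is restricted. For $p\notin S$ and a quintic algebra $K$ put $u_p=p^{-2s}W(\Phi_p,K\otimes\Q_p,s)$. For squarefree $q$ prime to $S$ we define
\[
F_q(s)=\sum_{K\in\Sigma}\frac{|D_K|^{-s}}{\#\aut K}\prod_{p\mid q}u_p\prod_{p\nmid q,\ p\notin S}(1+u_p).
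\]
We have $u_p\ll p^{-2}$ for $\sigma\ge1$. Since $1=(1+u_p)-u_p$, for $\sigma>1$,
\begin{equation}\label{eq:sieve}
\sum_{K\in\Sigma}\frac{|D_K|^{-s}}{\#\aut K}=\sum_q\mu(q)F_q(s).
\end{equation}

\begin{prop}\label{prop:Fq}
$F_q(s)$ continues to $\sigma\ge\sigma_0$ with polynomial growth. Its only possible pole there is a simple pole at $s=1$. On the line $\sigma=\sigma_0$,
\[
\sum_{q\le Q}|F_q(s)|\ll|s|^CQ^{9-10\sigma_0+\ve}.
\]
\end{prop}
\begin{proof}
Let $K$ be an \'etale quintic algebra. The sum of $(-1)^{k-1}(k-1)!$ over its unordered decompositions into $k\ge1$ factors is $1$ if $K$ is a field, and $0$ otherwise. So $F_q$ is a fixed linear combination of the analogous sums over all tuples of type $\nu$ in a real orbit. We treat each of these sums separately. At $p\in S$ the local condition is represented by a sum of functions $\varphi_K$.

Suppose that $\nu\ne(5)$. Then $d\le3$. By \eqref{eq:Wred} and Proposition \ref{prop:m} (3), both $u_p$ and $1+u_p-W(\one,K,s)$ are $O(p^{-2\sigma})$, where $W$ now refers to $\nu$. We write each of them as $\sum_{K'}c_{K'}(s)W(\varphi_{K'},K,s)$. This sum has boundedly many terms, and the $c_{K'}(s)$ are holomorphic and $O(p^{-2\sigma})$. We expand the Euler product and apply Proposition \ref{prop:convex}. A collection of type $(a,b)$ with coefficient $O(p^{e})$ has the exponent $e+a\sigma+b(1-\sigma)$, and its sum converges if this is less than $-1$. Here the exponents are
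\[
-2\sigma+\tfrac{13}2(1-\sigma)\qquad\text{and}\qquad-3\sigma+8(1-\sigma).
\]
Both are less than $-1$ for $\sigma\ge\sigma_0$. So the whole expansion, including the sum over $q$, converges absolutely and locally uniformly after multiplication by $(s-1)^l$.

Suppose that $\nu=(5)$. Since $m_0=n_1$,
\begin{equation}\label{eq:Rp}
R_p:=1+u_p-W(\one,K,s)=\sum_{j\ge2}(m_{j-1}-n_j)p^{-2js}.
\end{equation}
We write $R_p=p^{-2s}W(\Phi_p^\flat,K,s)+c_K(s)$, so that $c_K(s)\ll\sum_{j\ge2}(n_{j-1}+n_j)p^{-2j\sigma}$. For $\sigma_0\le\sigma\le1$, Proposition \ref{prop:n} and \eqref{eq:lct} give $c_K(s)\ll p^{2-6\sigma}$ if $d=0$, and $c_K(s)\ll p^{1-4\sigma}$ if $d>0$. We expand as before. The collections which occur are as follows.
\[
\begin{array}{|c|c|c|c|c|}\hline
\text{function}&\text{coefficient}&\text{type}&\text{exponent}&\text{at }\sigma_0\\ \hline
\Phi_p\ (p\mid q)&p^{-2\sigma}&(0,8)&8-10\sigma&-0.99\\
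\Phi_p^\flat&p^{-2\sigma}&(-3/2,21)&21-24.5\sigma&-1.0255\\
\varphi_K\ (d=0)&p^{2-6\sigma}&(0,21)&23-27\sigma&-1.273\\
\varphi_K\ (d>0)&p^{1-4\sigma}&(-1,23)&24-28\sigma&-1.172\\ \hline
\end{array}
\]
The sums for the last three rows converge for $\sigma\ge\sigma_0$, and the first row gives the stated bound. The pole at $s=1$ is at most simple, because $F_q(\sigma)\ll(\sigma-1)^{-1}$ as $\sigma\to1+$ by (F5).
\end{proof}

\section{Short vectors}\label{sec:short}

For a unimodular lattice $\Lambda\subset\R^{10}$ with successive minima $\lambda_1\le\dots\le\lambda_{10}$, put $\alpha(\Lambda)=\prod_i\max(1,\lambda_i^{-1})$. A ball of radius $T\ge1$ contains $O(T^{10}\alpha(\Lambda))$ points of $\Lambda$.

For a flag $F$ modulo $q$, the lattice $\Lambda_F=q^{-1/5}M_F$ is unimodular. Its dual is
\[
\Lambda_F^*=q^{-4/5}\{B\in\wedge^2\Z^5\mid B\bmod p\in L_p\wedge U_p\text{ for all }p\mid q\}.
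\]
The number of flags is $q^8\,\overline{\Phi_q}\ll q^{8+\ve}$. We call a pair $(B,B')$ \emph{generic} if every non-trivial complex linear combination of $B$ and $B'$ has rank $4$.

\begin{lem}\label{lem:counts}
Let $r,r'>0$. Summed over all flags $F$, the number of
\begin{itemize}
\item[(1)] non-zero $A\in\Lambda_F$ with $|A|\le r$ is $O(q^{8+\ve}r^{10})$;
\item[(2)] $B\in\Lambda_F^*$ of rank $2$ with $|B|\le r$ is $O(q^{7+\ve}r^5)$;
\item[(3)] $B\in\Lambda_F^*$ of rank $4$ with $|B|\le r$ is $O(q^{8+\ve}r^{10})$;
\item[(4)] generic pairs in $\Lambda_F^*$ with $|B|\le r$ and $|B'|\le r'$ is $O(q^{8+\ve}(rr')^{10})$.
\end{itemize}
\end{lem}
\begin{proof}
(1) A non-zero form modulo $p$ is orthogonal to $O(p^6)$ flags, as one sees by separating the case $L\subset\ker A$. Let $e\mid q$ be the product of the primes at which the integral form vanishes. The count is
\[
\ll q^{6+\ve}\sum_{e\mid q}e^2(rq^{1/5}/e)^{10}.
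\]

(2) There are $O(H^5)$ integral elements of rank $2$ and norm at most $H$ \cite{Sc}. Through a point of $\Gr(2,5)(\F_p)$ there are $O(p^3)$ lines. So the count is
\[
\ll q^{\ve}\sum_{e\mid q}(rq^{4/5}/e)^5(q/e)^3e^8 .
\]

(3), (4) By the normal forms of alternating forms and pencils, $\spl_5$ is transitive on forms of rank $4$, and on generic pairs, over every field of characteristic $0$. The stabilizers are $\operatorname{Sp}_4\ltimes\mathbb G_a^4$ and $\mathbb G_a^4$, and the complements of these orbits have codimension at least $2$. So Weil's mean value formula \cite{We} applies. It says that the sum of a function over the rational points of the orbit, averaged over $\spl_5(\A)/\spl_5(\Q)$, is its integral over $\A^{10}$ or $\A^{20}$.

At the finite places we take the function which counts flags, and at infinity we take balls of twice the given radii. Restricting the average to a fixed neighborhood of the identity gives the bounds.
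\end{proof}

\begin{lem}\label{lem:box}
Let $1\le D$ and $H\le q^C$. The sum of $\Phi_q(x)$ over $x\in V_\Z$ with $P(x)\ne0$, $|A_1|\le H/D$ and $|A_2|,|A_3|,|A_4|\le H$ is $O(q^\ve H^{40}D^{-7})$.
\end{lem}
\begin{proof}
Let $g=(I_5,H\operatorname{diag}(D^{-1},1,1,1))$ and $Y=\chi(g)=H^{40}D^{-10}$. Let $\mathcal U$ be a compact neighborhood of $1$ in $G_\R$. For $y\in\mathcal Ug^{-1}$ and $x$ as in the lemma, $yx$ lies in a fixed ball. The fibers of $\mathcal Ug^{-1}\to G_\R/G_\Z$ have $O(D^3)$ elements.

For fixed $x$, the set of $y\in G_\R$ with $\chi(y)\asymp Y^{-1}$ and $yx$ in the ball has measure $O(Y/|P(x)|)$. This is because Haar measure corresponds to $|P(z)|^{-1}dz$. The set is empty unless $|P(x)|\ll Y$. Integrating over $y$ and unfolding, we find that the sum is
\[
\ll D^3Y\sum_{x\in G_\Z\backslash V_\Z,\ 0<|P(x)|\ll Y}\Phi_q(x)|P(x)|^{-1}.
\]
Now use \eqref{eq:apriori}.
\end{proof}

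The number of quadruples in a bounded region grows like $\alpha^4$. So the point of the next proposition is that its exponent is greater than $4$. We put $\theta=10^{-3}$.

\begin{prop}\label{prop:escape}
Let $1\le T\le q$ and $Z\ge1$. Consider the flags $F$ such that $Z\le\alpha(\Lambda_F)<2Z$ and $\Lambda_F^4$ contains a point $q^{-1/5}x$ of norm at most $T$ with $x$ irreducible. Their number is $O(q^{8+\ve}T^CZ^{-4-\theta})$.
\end{prop}
\begin{proof}
We may assume that $Z^\theta/T$ is large, since otherwise the bound is trivial. At the cost of a factor $q^\ve$, we fix every successive minimum of $\Lambda_F$ up to a factor $2$. Let $\mathcal N$ be the number of remaining flags divided by $q^{8+\ve}$. Put
\[
k'=\#\{i\mid\lambda_i<Z^{-\theta}\},\quad k=\#\{i\mid\lambda_i\le T\},\quad m=\#\{i\mid\lambda_i>Z^\theta\}.
\]
We fix these numbers too. We have $k'\le k\le10-m$. The successive minima of $\Lambda_F^*$ satisfy $\mu_j\asymp\lambda_{11-j}^{-1}$. By Minkowski's second theorem,
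\begin{equation}\label{eq:minima}
\lambda_1\cdots\lambda_{k'}\ll Z^{-0.99},\qquad\mu_1\cdots\mu_m\ll Z^{-0.99}.
\end{equation}
In particular $k',m\ge1$.

\smallskip\noindent\emph{Case I: $k'\le2$.}
Here $\lambda_1^2\ll Z^{-0.99}$, and Lemma \ref{lem:counts} (1) gives $\mathcal N\ll Z^{-4.95}$.

\smallskip\noindent\emph{Case II: $k'\ge3$ and $m\ge4$.}
Choose independent vectors realizing the $\lambda_i$, and let $E_j$ be the span of the first $j$. The components of $x$ span a four-dimensional subspace of $E_k$. Since $k\le6$ and $k'\ge3$, this subspace meets $E_{k'}$ non-trivially. So $P$ is not identically zero on $E_{k'}\times E_k^3$.

Consider the quadruples of lattice vectors in this space whose coefficient at the $i$-th chosen vector is bounded by $100Z^{-\theta}/\lambda_i$ in the first component, and by $100T/\lambda_i$ in the others. At most six of the $\lambda_i$ are less than $1$, so there are $\gg Z^{4-6\theta}$ such quadruples. Since $\deg P=40$, at least half of them have $P\ne0$. Lemma \ref{lem:box}, with $H\asymp q^{1/5}T$ and $D=Z^\theta$, gives
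\[
\mathcal NZ^{4-6\theta}\ll T^{40}Z^{-7\theta},
\]
as required.

\smallskip\noindent\emph{Case III: $m\le3$.}
Choose independent $B_1,\dots,B_m\in\Lambda_F^*$ with $|B_j|=\mu_j$. Since $\mu_jT<1$, they are orthogonal to the components of $x$. So the intersection of their projective span with $\Gr(2,5)$ lies on $S_x$. It is cut out by quadrics over $\Q$ in a space of dimension at most $2$. If it were infinite, it would contain a curve of degree at most $2$ defined over $\Q$. This is impossible since $x$ is irreducible. Hence it consists of at most four points.

We show that $\mathcal N\ll(\mu_1\cdots\mu_m)^{33/8}$. By \eqref{eq:minima} this is enough, as $0.99\cdot33/8>4.08$.

Suppose that $B_1$ has rank $4$. If $m\le2$, Lemma \ref{lem:counts} (3) gives $\mathcal N\ll\mu_1^{10}\le(\mu_1\cdots\mu_m)^5$. If $m=3$, then $(B_1,B')$ is generic for some $B'$ of norm $O(\mu_3)$. So (4) gives $\mathcal N\ll(\mu_1\mu_3)^{10}\le(\mu_1\mu_2\mu_3)^5$.

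Suppose that $B_1$ has rank $2$. Since $\mu_1\ge q^{-4/5}$, Lemma \ref{lem:counts} (2) gives
\begin{equation}\label{eq:rank2}
\mathcal N\ll q^{-1}\mu_1^5\le\mu_1^{25/4}.
\end{equation}
This settles $m=1$.

If $m=2$, there is $B\in\Lambda_F^*$ of rank $4$ and norm $O(\mu_2)$. The Pfaffians of $q^{4/5}B$ are divisible by $q$ and are not all zero, so $\mu_2\gg q^{-3/10}$. Hence $\mathcal N\ll\mu_1^5\mu_2^{10/3}\le(\mu_1\mu_2)^{25/6}$.

If $m=3$, the non-generic pairs lie in a proper subvariety of bounded degree of $\langle B_1,B_2\rangle\times\langle B_1,B_2,B_3\rangle$. So the number of generic pairs in $\Lambda_F^*$ with $|B|\ll\mu_2$ and $|B'|\ll\mu_3$ is
\[
\gg\frac{\mu_2}{\mu_1}\cdot\frac{\mu_3^2}{\mu_1\mu_2}.
\]
By Lemma \ref{lem:counts} (4), $\mathcal N\ll\mu_1^2\mu_2^{10}\mu_3^8$. The geometric mean of this and \eqref{eq:rank2} is
\[
\mu_1^{33/8}\mu_2^5\mu_3^4\le(\mu_1\mu_2\mu_3)^{33/8}.\qedhere
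\]
\end{proof}

\section{Equidistribution}\label{sec:equi}

Fix a flag $F$, and an integral matrix $\gamma$ of determinant $q^2$ with $\gamma\Z^{10}=M_F$. Let $\Gamma(N)\subset\spl_{10}(\Z)$ be the principal congruence subgroup of level $N$. Let $\nu_q$ be the invariant probability measure on the closed orbit
\[
\wedge^2(\spl_5(\R))\,q^{-1/5}\gamma\,\Gamma(N)\subset\spl_{10}(\R)/\Gamma(N).
\]

We use \cite[Theorem 1.5]{EMMV} in the following form. Let $\mathcal Y$ be an adelic homogeneous subset of $\spl_{10}(\A)/\spl_{10}(\Q)$. Suppose that it comes from a simply connected semisimple $\Q$-group whose image is a maximal connected subgroup. Then the average over $\mathcal Y$ of a smooth compactly supported function $\Theta$ differs from its average over the whole space by $O(\vol(\mathcal Y)^{-\kappa_0}\mathcal S(\Theta))$. Here $\kappa_0>0$ is absolute, and $\vol(\mathcal Y)^{-1}$ is the measure of the part of the acting group in a fixed bounded neighborhood of $1$. The adelic Sobolev norm $\mathcal S$ has polynomial weights in the level and the height.

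\begin{lem}\label{lem:EMMV}
Let $\Theta$ be a smooth function on $\spl_{10}(\R)/\Gamma(N)$, supported where $\alpha\le R$. Suppose that its invariant derivatives up to a sufficiently large fixed order are bounded by $B$. Then
\[
\int\Theta\,d\nu_q=\int\Theta\,dg+O(q^{-4\kappa_0}(NR)^CB).
\]
\end{lem}
\begin{proof}
By strong approximation, $\nu_q$ is the image of the adelic homogeneous measure for the embedding $\gamma^{-1}\wedge^2(\cdot)\gamma$ of $\spl_5$. This subgroup is maximal, because $\mathfrak{sl}_{10}/\mathfrak{sl}_5$ is irreducible of dimension $75$. The acting group at infinity does not depend on $q$. So
\[
\vol(\mathcal Y)\asymp\prod_{p\mid q}\vol(\spl_5(\Z_p))/\vol(J_p),
\]
where $J_p$ is the stabilizer of $M_F\otimes\Z_p$ in $\spl_5(\Q_p)$.

We may assume that $F$ is the standard flag at $p$. The compact group $J_p$ contains an Iwahori subgroup, so it is parahoric. If it were maximal, then $M_F\otimes\Z_p$ would be a multiple of $\wedge^2$ of a diagonal lattice, as $\wedge^2$ is irreducible modulo $p$. The valuations $e_{ij}$ of its coordinates would then satisfy $e_{12}+e_{45}=e_{14}+e_{25}$. But the two sides are $1$ and $0$. So $J_p$ has index at least $p^4$ in a maximal parahoric subgroup, and these all have the same volume. Therefore $\vol(\mathcal Y)\gg q^4$.
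\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Let $H=\spl_5\times\spl_4$, so that $[G_\Z:H_\Z]=2$. Choose $f\in C_c^\infty(V^+)$ with $\int_{H_\R}f(hx)\,dh=\psi(|P(x)|)$ on $V^+$. Let $\mathcal F$ be a fundamental domain for $H_\R/H_\Z$ which is a product of fundamental domains in Siegel sets. With $\lambda=Y^{1/40}$,
\begin{equation}\label{eq:unfold}
N(\phi\,\Phi_q,Y)=\frac12\int_{\mathcal F}\sum_F\ \sum_{x\in M_F^4\text{ irreducible}}\phi(x)f(hx/\lambda)\,dh .
\end{equation}
The definition of $\kappa$ gives $\frac12\vol(\mathcal F)\int f=\kappa\int\psi$.

We take parameters $q^{\delta_1}\le T\le R$, which will be small powers of $q$. Let $\omega$ be a smooth function on the space of unimodular lattices, with values in $[0,1]$ and bounded derivatives, which is $1$ where $\alpha\le R$ and is supported where $\alpha\ll R$. It is obtained by convolution. We write $\|h\|$ for the largest entry of $h$ and $h^{-1}$ in absolute value.

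\smallskip\noindent\emph{Step 1: the region $\|h\|>T$.}
We first omit the weight $\Phi_q$. By \cite[Lemma 11]{Bh}, the irreducible points with $x_{121}=0$ contribute $O(Y^{39/40})$ to the integral over $\mathcal F$. If a point with $x_{121}\ne0$ occurs for a given $h$, then all sides of the corresponding box are $\gg1$, so it contains $O(Y)$ integral points. The region $\|h\|>T$ has measure $O(T^{-c})$ for some $0<c<1$. By H\"older's inequality and \eqref{eq:apriori}, its contribution to \eqref{eq:unfold}, with absolute values, is
\[
\ll Yq^\ve T^{-c/17}.
\]

\smallskip\noindent\emph{Step 2: the terms with $\|h\|\le T$ and $\alpha(h_1\Lambda_F)>R$.}
Here $\alpha(\Lambda_F)\gg RT^{-C}$. The inner sum has $O(T^C\alpha(\Lambda_F)^4)$ terms, and each of them has $|q^{-1/5}x|\ll T^C$. By Proposition \ref{prop:escape}, summed over dyadic $Z$, these terms contribute
\[
\ll Yq^\ve T^CR^{-\theta}.
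\]

Up to these two errors, we may therefore insert the factor $\omega(h_1\Lambda_F)$ in \eqref{eq:unfold} and restrict to $\|h_2\|\le T$, with no restriction on $h_1$.

\smallskip\noindent\emph{Step 3: the sum over all points.}
Fix $h_2$ with $\|h_2\|\le T$. Let $N$ be the period of $\phi$, and put
\[
\Theta(g)=\sum_{y\in(\Z^{10})^4}\phi(\gamma y)\,f\big(q^{1/5}\lambda^{-1}(g\otimes h_2)y\big).
\]
The group $\spl_5(\Z)$ is transitive on flags. So if we drop the irreducibility condition, the sum over $F$ and the average over $h_1$ give $q^8\,\overline{\Phi_q}\int\omega\Theta\,d\nu_q$.

The derivatives of $\omega\Theta$ are $O(R^C)$. By Lemma \ref{lem:EMMV}, we may replace $\nu_q$ by Haar measure with error $O(R^Cq^{-4\kappa_0})$ in the integral. We have $\Theta\ll T^C\alpha^4$, and $\alpha\in L^5$ \cite[Lemma 3.10]{EMM}. So removing $\omega$ changes the integral by $O(T^CR^{-1})$.

Only linearly independent quadruples occur in $\Theta$, and $\gamma$ is invertible modulo $N$. So Siegel's mean value formula for four vectors in $\R^{10}$, in its adelic form \cite{We}, gives
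\[
\int\Theta\,dg=\overline\phi\,q^{-8}Y\int f .
\]
Integrating over $h_2$, we obtain the main term of the theorem, with a further error $O(Yq^\ve T^{-c})$.

\smallskip\noindent\emph{Step 4: reducible points.}
For a prime $p\in[R,2R]$ not dividing $q$, let $\iota_p$ be the characteristic function of the points whose algebra modulo $p$ is $\F_{p^5}$. Then $\overline{\iota_p}\gg1$. The function
\[
w=\Big(1-\sum_p\iota_p\Big/\sum_p\overline{\iota_p}\Big)^2
\]
is non-negative, equals $1$ at reducible points, and has mean $O(R^{-1}\log R)$. It is a linear combination of bounded functions of period at most $4R^2$, and the sum of the absolute values of the coefficients is bounded.

We apply Lemma \ref{lem:EMMV} to each of these functions as in Step 3, with $f$ replaced by a smooth majorant of $|f|$. We then recombine them and drop $\omega$ by positivity. The reducible points added in Step 3 thus contribute
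\[
\ll Yq^\ve(R^{-1}+R^Cq^{-4\kappa_0}).
\]

\smallskip
Altogether, the error is
\[
\ll Yq^\ve\big(T^{-c/17}+T^CR^{-\theta}+R^Cq^{-4\kappa_0}\big).
\]
We choose $R$ to be a small power of $q$, then $T$ to be a small power of $R$, and finally $\delta_1$ small enough. This proves Theorem \ref{thm:main} (1).
\end{proof}

\section{Quintic fields}\label{sec:fields}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
There are $O(X^{1/4+\ve})$ cyclic quintic fields, so we may use the weights $1/\#\aut K$. For a Dirichlet series $F=\sum c(j)j^{-s}$ we write $F[X]=\sum c(j)\psi(j/X)$. By \eqref{eq:sieve}, we have to evaluate $\sum_q\mu(q)F_q[X]$.

We substitute $1+u_p=W(\one,K,s)+R_p$ and write $F_q=\sum_rF_{q,r}$, where $r$ is the product of the primes at which $R_p$ is chosen. Let $\Theta_p$ be the characteristic function of the points which are maximal at $p$ and satisfy the condition of $\Sigma$ at $p$. For $p\notin S$ we have $W(\Theta_p,K,s)=1$. Hence
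\begin{equation}\label{eq:Fqr}
\begin{gathered}
F_{q,r}[X]=\sum_{r=r_1r_2}N\big(\phi_{r_1,r_2}\Phi_q,\ X/(qr_2)^2\big),\\
\phi_{r_1,r_2}=\Phi_{r_2}\prod_{p\in S}\Theta_p\prod_{p\mid r_1}(\Theta_p-1).
\end{gathered}
\end{equation}
The function $\phi_{r_1,r_2}$ is $O(r^9)$. It has a period which is $O(r^2)$ and prime to $q$.

By \eqref{eq:Bh}, as $\sigma\to1+$, the function $(\sigma-1)F_{q,r}(\sigma)$ tends to
\[
\rho_{q,r}=\kappa\sum_{r=r_1r_2}(qr_2)^{-2}\,\overline{\phi_{r_1,r_2}}\;\overline{\Phi_q}.
\]
By Section \ref{sec:local1}, the series \eqref{eq:Rp} is $O(p^{-5/2})$ for $\sigma\ge1$, even with absolute values on its coefficients. So by (F5), the coefficients $c(j)$ of $F_{q,r}$ satisfy
\[
\sum_j|c(j)|j^{-\sigma}\ll q^{-2+\ve}r^{-2}(\sigma-1)^{-1}\qquad(1<\sigma\le2).
\]
It follows that the residue of $F_q$ at $s=1$ is $\rho_q=\sum_r\rho_{q,r}$, and that
\begin{equation}\label{eq:trivial}
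E_{q,r}:=F_{q,r}[X]-\rho_{q,r}X\int\psi\ll X^{1+\ve}q^{-2+\ve}r^{-2}.
\end{equation}

Let $\eta>0$ be small. We estimate $\sum_{q,r}\mu(q)E_{q,r}$ in three ranges.

\smallskip\noindent
(i) $q\le X^{1/10-\eta}$. We sum over $r$ first, apply Mellin inversion, and move the contour to $\sigma_0$. By Proposition \ref{prop:Fq}, the total is
\[
\ll X^{\sigma_0+(1/10-\eta)(9-10\sigma_0)+\ve}=X^{9/10-\eta/100+\ve}.
\]

\noindent
(ii) $q>X^{1/10+\eta}$, or else $q>X^{1/10-\eta}$ and $r>X^{2\eta}$. By \eqref{eq:trivial}, the total is $O(X^{9/10-\eta+\ve})$.

\smallskip\noindent
(iii) $X^{1/10-\eta}<q\le X^{1/10+\eta}$ and $r\le X^{2\eta}$. In \eqref{eq:Fqr}, the number $Y=X/(qr_2)^2$ satisfies $X^{-14\eta}\le Y/q^8\le X^{10\eta}$. If $\eta$ is small in terms of $\delta_1$ and $X$ is large, then Theorem \ref{thm:main} (1) applies to every term. Its main terms add up to $\rho_{q,r}X\int\psi$. So the total is $O(X^{9/10+C\eta-\delta_1/10})$.

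\smallskip
For small $\eta$, all three bounds are $O(X^{9/10-\delta})$ with an absolute $\delta>0$. The coefficient $\sum_q\mu(q)\rho_q$ of the main term equals $c_\Sigma$, by the definition of $c_\Sigma$.

Finally, let $F(s)=\sum_{K\in\Sigma}|D_K|^{-s}$. For $\sigma>1$,
\[
\int_0^\infty F[X]\,X^{-s-1}dX=F(s)\int_0^\infty\psi(t)t^{s-1}dt .
\]
The function $F[X]$ vanishes for small $X$. By the asymptotic formula, the left side continues to $\sigma>9/10-\delta$, with at most a simple pole at $s=1$. For any given $s$ we can choose $\psi$ so that the last integral is non-zero. This gives the continuation of $F(s)$ and finishes the proof.
\end{proof}

\end{document}
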